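\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem*{mainteo}{Main Theorem}
\newtheorem*{mainteoformal}{Main Theorem (Precise Statement)}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{assumption}[teo]{Assumption}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Wu}{\mathcal{W}^u}
\newcommand{\cl}{\mathfrak{c}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inv}{^{-1}}

\title[Robust transitivity and zero Euler characteristic]{Robustly transitive and stably ergodic diffeomorphisms on manifolds with zero Euler characteristic}
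\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed connected manifold of dimension at least five with zero Euler characteristic is shown to support a smooth volume-preserving diffeomorphism which is $C^1$-robustly transitive and stably ergodic. In particular, a sphere of dimension at least four supports such a diffeomorphism exactly when its dimension is odd. The examples are partially hyperbolic with a one-dimensional unstable bundle, and they exist in every isotopy class which preserves a homotopy class of nonsingular vector fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Robust dynamics and the topology of the manifold}

Robust dynamical properties force invariant structures in the tangent bundle. A robustly transitive diffeomorphism is Anosov on a surface \cite{Ma2}, is partially hyperbolic in dimension three \cite{DPU}, and has a dominated splitting in any dimension \cite{BDP}. Stable ergodicity has similar consequences \cite{BFP}. One of the main reasons for classifying partially hyperbolic systems is to learn which manifolds and which isotopy classes can carry robust dynamics.

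In low dimensions the known answers are rigid. The torus is the only surface which occurs. The 3-sphere has no partially hyperbolic diffeomorphism with three invariant bundles \cite{BI}. On 3-manifolds with solvable fundamental group, Hammerlindl and Potrie proved that such diffeomorphisms are leaf conjugate to algebraic models unless they have an attracting or repelling torus \cite{HP}.

This paper shows that from dimension five on, a nonsingular vector field is all that robust dynamics needs.

\begin{mainteo}
Every closed connected manifold of dimension at least five with zero Euler characteristic supports a smooth volume-preserving diffeomorphism which is
\begin{itemize}
\item partially hyperbolic,
\item $C^1$-robustly transitive, and
\item stably ergodic.
\end{itemize}
\end{mainteo}

The hypothesis holds for every closed connected manifold of odd dimension $n\ge5$. In \cite[Question 1]{Po}, Potrie asks whether some 3-manifold has no robustly transitive or stably ergodic diffeomorphism, whether $S^3$ has one, and whether $\mathbb T^3$ has a robustly transitive diffeomorphism homotopic to the identity. Our results settle the three corresponding questions in all odd dimensions $n\ge 5$. The method gives nothing in dimensions three and four, or when the Euler characteristic is not zero.

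To our knowledge, no sphere was known to support a robustly transitive or stably ergodic diffeomorphism. The classical examples \cite{Sh,Ma1,BD,BV,GPS,Ta} come from Anosov systems by products and deformations. The partially hyperbolic systems on simply connected manifolds in \cite{GORH,FG} live on torus bundles, and the surgeries of \cite{Go} start from existing examples. Density theorems such as \cite{ACW,CP} also need a partially hyperbolic diffeomorphism to begin with. Dolgopyat and Pesin constructed Bernoulli diffeomorphisms with non-zero exponents on every closed manifold of dimension at least two \cite{DP}, but that construction provides no robustness.

Our diffeomorphisms are smooth versions of the baker's transformation. Most of the volume is cut into wide flat layers, and each layer is sent to a thin column. The remaining set has small volume but carries all of the topology. Two facts allow us to extend the map over it.
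\begin{itemize}
\item[(i)] In dimension at least five, each homotopy class of cone fields contains one into which all of the others can be mapped by diffeomorphisms.
\item[(ii)] Once a single vector field is mapped into a fixed cone field, reparameterizing its orbits gives both an invariant cone field and an invariant volume.
\end{itemize}

Several ingredients come from earlier work. Composing a strongly stretching map with a diffeomorphism which restores transversality is the idea of the $h$-transversalities of \cite{BGHP}. We obtain the transversality from corrugations in the style of Nash \cite{Na} and from Gromov's convex integration \cite{Gr}, which McDuff applied to even-contact structures \cite{McD}. The dynamical conclusions use the mostly contracting mechanism of Bonatti and Viana \cite{BV}; see also \cite{BuDP,Ta}.

\subsection{Precise definitions and statement of results}

Except in Theorem A, $M$ is a closed connected smooth manifold of dimension $n\ge5$. It need not be orientable. A \emph{volume} is a smooth positive density, and $\Diff_0(M)$ is the group of smooth diffeomorphisms isotopic to the identity.

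A diffeomorphism $f$ is \emph{robustly transitive} if every $C^1$-close diffeomorphism has a dense orbit. If $f$ preserves a volume $m$, it is \emph{stably ergodic} if every $C^1$-close diffeomorphism of class $C^{1+\alpha}$, $\alpha>0$, which preserves $m$ is ergodic.

We call $f$ \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^{cs}\oplus E^u$ into non-zero bundles and $k\ge1$ such that
\[
|Df^kv^u|>\max\{1,|Df^kv^{cs}|\}
\]
for all unit vectors $v^u\in E^u(x)$ and $v^{cs}\in E^{cs}(x)$. This is the weak form of partial hyperbolicity. The strong form studied in \cite{HP} cannot be required in the Main Theorem, as the tangent bundle of $S^5$ is not a sum of three non-zero subbundles. The bundle $E^u$ is tangent to the unstable foliation $\Wu$ \cite{HPS}.

\begin{mainteoformal}
Let $m$ be a volume on $M$, and let $f_0$ be a smooth diffeomorphism which preserves the homotopy class of some nonsingular vector field. Then $f_0$ is isotopic to a smooth diffeomorphism $f$ which preserves $m$ and has a neighborhood $\cU\subset\Diff^1(M)$ with the following properties.
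\begin{enumerate}
\item Every $g\in\cU$ is partially hyperbolic with $\dim E^u=1$, and $Dg$ preserves an orientation of $E^u$.
\item Every $g\in\cU$ is topologically mixing, and each of its unstable leaves is dense.
\item If $g\in\cU$ is $C^{1+\alpha}$ and preserves $m$, then $(g,m)$ is Bernoulli and has $n-1$ negative Lyapunov exponents.
\end{enumerate}
\end{mainteoformal}

When $\chi(M)=0$, one may take $f_0$ to be the identity. For spheres, the only obstruction is then the one coming from the tangent bundle.

\begin{teoA}
For $n\ge4$, the sphere $S^n$ supports a robustly transitive diffeomorphism if and only if $n$ is odd. The same holds for stably ergodic diffeomorphisms.
\end{teoA}

The condition on the isotopy class is also sharp.

\begin{teoB}
For an isotopy class of diffeomorphisms of $M$, the following are equivalent.
\begin{enumerate}
\item It preserves a homotopy class of nonsingular vector fields.
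\item It contains a partially hyperbolic diffeomorphism with $\dim E^u=1$ which preserves an orientation of $E^u$.
\item It contains such a diffeomorphism which is also robustly transitive and stably ergodic.
\end{enumerate}
\end{teoB}

\subsection{Main steps of the proof and organization of the paper}

A \emph{cone field} is a continuous family of non-zero closed convex cones $C(x)\subset T_xM$, none of which contains a line. Its nonsingular sections are all homotopic, so it determines a homotopy class of nonsingular vector fields. A \emph{configuration} is a finite ordered set of distinct points of $M$. Maps \emph{of baker type} are defined in Section \ref{sec-reduction} by four estimates on a single iterate.

The proof has three steps.

\begin{prop}\label{prop-absorb}
Every homotopy class $\cl$ of nonsingular vector fields on $M$ contains a cone field $D$ with the following property. For every cone field $C$ in $\cl$ and any two configurations $p,q$ of the same size, there is $h\in\Diff_0(M)$ with $h_*C\subset D$ and $h(p)=q$.
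\end{prop}

\begin{prop}\label{prop-build}
If $f_0$ preserves a homotopy class of nonsingular vector fields, then it is isotopic to a smooth diffeomorphism of baker type which preserves some volume.
\end{prop}

\begin{prop}\label{prop-dyn}
A diffeomorphism of baker type which preserves a volume $m$ has a neighborhood $\cU$ as in the Main Theorem.
\end{prop}

Section \ref{sec-reduction} proves Proposition \ref{prop-dyn} and deduces the theorems from the three propositions.

Section \ref{sec-forms} shows how to make a cone field transverse to a non-integrable hyperplane field. Section \ref{sec-absorb} uses this to prove Proposition \ref{prop-absorb}, one handle at a time.

Section \ref{sec-columns} constructs the columns and sends prescribed flow boxes onto them. Section \ref{sec-volume} constructs the layers, the volume and the diffeomorphism. Section \ref{sec-estimates} checks that it is of baker type, which proves Proposition \ref{prop-build}.

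Appendix \ref{app} contains two facts from differential topology.

\section{Reduction to maps of baker type}\label{sec-reduction}

Given a Riemannian metric and a smooth unit vector field $X$, write
\[
C(a)=\{tX+v:\ t\ge0,\ v\perp X,\ |v|\le at\}.
\]
A \emph{cone curve} is a regular $C^1$ curve whose velocity lies in the cone field under consideration.

\begin{defi}\label{def-baker}
A diffeomorphism $f$ is \emph{of baker type} if there are a cone field $C(a)$, a compact set $\cG\subset M$, and constants $\ell,\delta_0,C_0>0$ and $N,E,\Lambda\ge1$ such that the following hold.
\begin{itemize}
\item[(B1)] $Df$ maps the non-zero vectors of $C(a)$ into its interior and expands them by a factor greater than $2$. On the closure of $M\setminus\cG$, the factor is greater than $\Lambda$.
\item[(B2)] If $c$ is a cone curve of length $\ell$, then $f(c)$ has length at most $N\ell$ and is $\delta_0/2$-dense in $M$.
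\item[(B3)] If $z$ lies on a cone curve $c$ of infinite length in both directions and $d(x,z)\le\delta_0$, then there is $z'$ at distance at most $C_0d(x,z)$ from $z$ along $c$ such that
\[
d(f(x),f(z'))\le\begin{cases}\frac14d(x,z)&\text{if }x\in\cG,\\ E\,d(x,z)&\text{otherwise.}\end{cases}
\]
\item[(B4)] $\Lambda^\kappa\ge16N$, where $\kappa$ is defined by $(4E)^\kappa=2^{1/4}$.
\end{itemize}
\end{defi}

Thus $f$ contracts transversally on $\cG$. Outside $\cG$ it stretches cone curves so much that few points can go there often.

\begin{assumption}
In this section, $f$ is of baker type and preserves $m$. The neighborhood $\cU$ is so small that each $g\in\cU$ satisfies (B1), has Jacobian at most $2$, and is such that $g\circ f\inv$ is $2$-Lipschitz. We fix $g\in\cU$.
\end{assumption}

Item (1) of the Main Theorem follows from (B1) and the cone criterion \cite[Appendix B]{BDV}. Unstable leaves are cone curves. The map $g$ satisfies (B2) with $2N\ell$ and $\delta_0$ in place of $N\ell$ and $\delta_0/2$, and (B3) with the factors $\frac12$ and $2E$. Define
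\[
n_k(x)=\#\{0\le i<k:\ g^i(x)\notin\cG\},\qquad w_k(x)=2^{-k}(4E)^{n_k(x)}.
\]
Then $w_k(x)$ is the product of the factors in (B3) along the orbit of $x$. Let $B_k=\{x:n_k(x)\ge\kappa k\}$.

\begin{lemma}\label{lem-deviation}
$m(B_k)=O(4^{-k})$.
\end{lemma}

\begin{proof}
By (B2), $g$ multiplies the length of a cone curve of length at least $\ell$ by at most $4N$. If $c$ is an orbit segment of $X$ of length $\ell$, then $g^k(c)$ therefore has length at most $(4N)^k\ell$. At points of $B_k$, the map $g^k$ stretches $c$ by at least $\Lambda^{\kappa k}\ge(16N)^k$. Hence $c\cap B_k$ has length at most $4^{-k}\ell$. Now apply Fubini's theorem in finitely many flow boxes of $X$.
\end{proof}

Let $d_u$ denote distance along unstable leaves. The next lemma follows from (B3) by induction.

\begin{lemma}\label{lem-shadow}
Let $k\le\infty$. Suppose $w_i(x)\le1$ for all $i<k$ and $d(x,z_0)\le\delta_0$. Then there are points $z_i\in\Wu(g^i(z_0))$ such that, for $i<k$,
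\[
d(g^{i+1}(x),z_{i+1})\le\delta_0w_{i+1}(x),\qquad d_u(z_i,g\inv(z_{i+1}))\le C_0\delta_0w_i(x).
\]
\end{lemma}

\begin{lemma}\label{lem-mixing}
If $J$ is an unstable arc and $V$ is a non-empty open set, then $g^k(J)$ meets $V$ for all $k\ge k_0$, where $k_0$ depends only on $V$ and the length of $J$.
\end{lemma}

\begin{proof}
Take a ball $B(y,2r)\subset V$. By Lemma \ref{lem-deviation}, $m(g^k(B_k))=O(2^{-k})$. For large $k$, there is thus $x\notin B_k$ with $g^k(x)\in B(y,r)$. Choose $j\in[k/2,k]$ which maximizes $w_j(x)$ and put $x'=g^j(x)$. Then $w_i(x')\le1$ for $i\le k-j$, and
\[
w_{k-j}(x')\le w_k(x)/w_{\lceil k/2\rceil}(x)\le2^{-\lfloor k/2\rfloor}(4E)^{\kappa k}\le2^{1-k/4}.
\]
Let $J'$ be the middle third of $J$. For large $k$, the arc $g^{j-1}(J')$ is longer than $\ell$, so $g^j(J')$ has a point $z_0$ within $\delta_0$ of $x'$. Lemma \ref{lem-shadow} gives a point $z_{k-j}$ within $2^{1-k/4}\delta_0$ of $g^k(x)$. Its image under $g^{-k}$ is within $2^{1-j}C_0\delta_0$ of $J'$ along the leaf. For large $k$, this shows that $z_{k-j}\in V\cap g^k(J)$.
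\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-dyn}]
Lemma \ref{lem-mixing} shows that $g$ is topologically mixing. Applied to an arc of length one in $g^{-k_0}(\Wu(x))$, it shows that $\Wu(x)$ meets $V$. This gives item (2).

Suppose now that $g$ is $C^{1+\alpha}$ and preserves $m$. By the Borel--Cantelli lemma, almost every $x$ satisfies $w_k(x)\le2^{-3k/4}$ for all large $k$. Letting $z$ tend to $x$ in (B3) shows that the map induced by $Dg$ on $TM/E^u$ has norm at most $w_1(x)$ at $x$. Hence there are $n-1$ negative exponents almost everywhere. By Pesin theory \cite{Pe,BaP}, for almost every $x$ the points whose forward orbits approach that of $x$ exponentially fast form an immersed hypersurface $W^s(x)$ transverse to $E^u$.

We claim that such a hypersurface meets every unstable leaf. Replacing $x$ by $g^j(x)$, where $j\ge0$ maximizes $w_j(x)$, assume that $w_i(x)\le1$ for all $i$. Any unstable leaf has a point $z_0$ within $\delta_0$ of $x$. With $z_i$ as in Lemma \ref{lem-shadow}, the points $g^{-i}(z_i)$ converge in this leaf to a point $z$, and $d(g^i(z),g^i(x))$ decays exponentially. This proves the claim.

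Fix $k\ge1$ and a continuous function $u$. Let $R$ be the set of full measure where the forward and backward Birkhoff averages of $u$ under $g^k$ exist and agree. By the absolute continuity of the stable lamination \cite{BaP}, we may choose $x$ as above such that $W^s(x)\setminus R$ is null in $W^s(x)$. The foliation $\Wu$ is absolutely continuous \cite{BrP}, so the unstable leaves through $W^s(x)\setminus R$ form a null set. By the claim, almost every point of $M$ is on an unstable leaf through $W^s(x)\cap R$. Forward averages are constant on $W^s(x)$ and backward averages are constant on unstable leaves. Therefore the backward average is constant almost everywhere.

All iterates of $g$ are thus ergodic. An ergodic volume with non-zero exponents is Bernoulli up to a finite period \cite{Pe}, and here the period must be one.
\end{proof}

We now deduce the theorems, assuming Proposition \ref{prop-build}.

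\begin{proof}[Proof of the Main Theorem and Theorems A and B]
Two volumes of equal total mass differ by an element of $\Diff_0(M)$ \cite{Mo}. After a conjugacy, the map given by Proposition \ref{prop-build} therefore preserves the prescribed volume. The Main Theorem follows from Proposition \ref{prop-dyn}.

In Theorem B, this shows that (1) implies (3). Clearly (3) implies (2). In case (2), a vector field spanning $E^u$ is mapped to a positive multiple of itself, which gives (1).

Odd spheres have zero Euler characteristic. Conversely, a manifold with a robustly transitive or stably ergodic diffeomorphism has a diffeomorphism with a dominated splitting \cite{BDP,BFP}. The tangent bundle of an even sphere has no non-trivial splitting, since its Euler class is not a product of classes of lower degree.
\end{proof}

\section{Non-integrable forms}\label{sec-forms}

A $1$-form $\beta$ is \emph{non-integrable at} $x$ if $\beta\wedge d\beta\ne0$ at $x$. It is \emph{nowhere integrable} if this holds at every point of $M$. The following is proved in Appendix \ref{app}.

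\begin{lemma}\label{lem-hprinciple}
Let $A\subset M$ be closed.
\begin{enumerate}
\item A nonsingular form which is non-integrable on $A$ can be $C^0$-approximated by nowhere integrable forms equal to it near $A$.
\item Suppose a path of nonsingular forms starts at a nowhere integrable form and is stationary near $A$. Then it can be $C^0$-approximated by smooth paths of nowhere integrable forms which start at the same form and are stationary near $A$.
\end{enumerate}
\end{lemma}

The forms in such a path need not be equivalent, but an approximate version of Gray's stability theorem holds.

\begin{lemma}\label{lem-gray}
Let $\beta_t$, $0\le t\le1$, be a smooth path of nowhere integrable forms which is stationary near a closed set $A$, and let $p$ be a configuration. For every $\eps>0$, there is $c\in\Diff_0(M)$, equal to the identity near $A$ and fixing $p$, such that $d_{C^0}(c,\mathrm{id})<\eps$ and $\|c^*\beta_0-\beta_1\|_{C^0}<\eps$.
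\end{lemma}

\begin{proof}
Ignore $p$ at first, and write $\beta\leadsto\beta'$ if the conclusion holds for the pair $\beta,\beta'$ and all $\eps$. This relation is transitive. Indeed, if $\beta\leadsto\beta'\leadsto\beta''$, choose $c_2$ for the second pair, then choose $c_1$ for the first pair with an error much smaller than $\|Dc_2\|\inv$, and use $c_1\circ c_2$.

Suppose that $\beta'=\beta+\rho\,ds$, where $s$ is a coordinate on a ball $O$, and $\rho$ is supported in $O\setminus A$. Suppose also that there are vector fields $e_1,e_2,e_3$ on $O$, tangent to the level sets of $s$, with
\begin{equation}\label{eq-frame}
\beta(e_1)=\beta(e_2)=0,\qquad d\beta(e_1,e_2)=\beta(e_3)=1.
\end{equation}
We show that $\beta\leadsto\beta'$. Take $\chi$ supported in $O\setminus A$ and equal to one on the support of $\rho$. Set
\[
Y(x,\theta)=2\rho\cos\theta\,e_1+\chi\sin\theta\,e_2.
\]
Let a prime denote $\partial/\partial\theta$, and let $\partial_Y\beta$ be the derivative of $\beta$ along $Y$ in the coordinates. The mean of $(\partial_Y\beta)(Y')$ over $\theta$ is $\frac12d\beta(2\rho e_1,\chi e_2)=\rho$. There is thus a compactly supported function $z(x,\theta)$, periodic in $\theta$, with $z'=\rho-(\partial_Y\beta)(Y')$. Define
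\[
c(x)=x+\eps Y(x,s/\eps^2)+\eps^2z(x,s/\eps^2)\,e_3(x).
\]
This map preserves $s$ and is $C^1$-close to the identity on each level set, so $c\in\Diff_0(M)$. We have
\[
Dc=\mathrm{id}+(\eps\inv Y'+z'e_3)\,ds+O(\eps),\qquad\beta_{c(x)}=\beta_x+\eps\,\partial_Y\beta+O(\eps^2).
\]
As $\beta(Y')=0$, it follows that $c^*\beta=\beta+\rho\,ds+O(\eps)$.

Now fix $t_0$. At each point, the covectors $\xi$ with $\xi\wedge\beta_{t_0}\wedge d\beta_{t_0}=0$ form a proper subspace. Hence $M$ is covered by finitely many coordinate balls in which, for each coordinate $s$, the form $\beta_{t_0}\wedge d\beta_{t_0}$ is non-zero on some three-dimensional subbundle of $\ker ds$. After shrinking the balls, frames as in \eqref{eq-frame} exist for every form $C^1$-close to $\beta_{t_0}$. If $t$ and $t'$ are close to $t_0$, a partition of unity writes $\beta_{t'}-\beta_t$ as a finite sum of $C^1$-small terms $\rho\,ds$. Adding them one at a time gives $\beta_t\leadsto\beta_{t'}$. By connectedness, $\beta_0\leadsto\beta_1$.

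Finally, $c\inv(p)$ tends to $p$ as $\eps\to0$. There is therefore a diffeomorphism $k$, equal to the identity near $A$ and $C^1$-close to it, with $k(p)=c\inv(p)$. Replace $c$ by $c\circ k$.
\end{proof}

We need notation to keep track of homotopy classes. Let $\Omega$ be either a cone field or a nonsingular form. A vector $v$ is \emph{$\Omega$-positive} if $v\in\interior\Omega$ in the first case, or if $\Omega(v)>0$ in the second. For a cone field $C$ and a closed set $A$, write $C\prec_A\Omega$ if
\begin{itemize}
\item the non-zero vectors of $C$ are $\Omega$-positive over $A$, and
\item a nonsingular section of $C$ is homotopic to an $\Omega$-positive vector field on $M$, through nonsingular fields which stay $\Omega$-positive over $A$.
\end{itemize}
By convexity, the choice of section does not matter. By compactness, the relation persists on a neighborhood of $A$ and under $C^0$-small changes of $\Omega$.

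\begin{lemma}\label{lem-positive}
Suppose $\beta$ is nowhere integrable and $C\prec_A\beta$. Then there is an arbitrarily $C^0$-small $c\in\Diff_0(M)$, equal to the identity near $A$ and fixing a given configuration, such that $\beta$ is positive on $c_*C$ over all of $M$.
\end{lemma}

\begin{proof}
Let $Y_t$ be a homotopy from a $\beta$-positive field to a section of $C$ which is $\beta$-positive near $A$. A partition of unity gives forms $\beta_t$ with $\beta_t(Y_t)>0$ such that $\beta_0=\beta$, $\beta_t=\beta$ near $A$, and $\beta_1$ is positive on $C$. By Lemma \ref{lem-hprinciple}, we may assume that they are nowhere integrable. Lemma \ref{lem-gray} gives $c$ such that $c^*\beta$ is positive on $C$.
\end{proof}

\begin{lemma}\label{lem-partial}
Suppose $\beta$ is nonsingular, $C\prec_A\beta$, and $S$ is a compact set such that either
\begin{enumerate}
\item $\beta$ is non-integrable on $S\setminus A$, or
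\item there are a function $\rho$ and a $1$-form $\alpha$ near $S$ with $\rho=0$ and $\beta\wedge d\rho\wedge\alpha\ne0$ on $S$.
\end{enumerate}
Then there is an arbitrarily $C^0$-small $c\in\Diff_0(M)$ with $c_*C\prec_{A\cup S}\beta$.
\end{lemma}

\begin{proof}
Take a closed neighborhood $A'$ of $A$ with $C\prec_{A'}\beta$. There is a nowhere integrable form $\hat\beta$, arbitrarily $C^0$-close to $\beta$, which agrees with $\beta$ at the points of $S\setminus\interior A'$. In case (1), this is Lemma \ref{lem-hprinciple}. In case (2), the form $\beta+\lambda\rho\alpha$ is non-integrable on $S$ for a large constant $\lambda$. Cut off the added term close to $S$, and then use the same lemma.

Apply Lemma \ref{lem-positive} to $\hat\beta$ and $A'$. The cone field $c_*C$ is $\hat\beta$-positive on $M$ and $\beta$-positive over $A'\cup S$. The linear homotopy from one of its sections to a field which is positive for both forms shows that $c_*C\prec_{A\cup S}\beta$.
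\end{proof}

\section{An absorbing cone field}\label{sec-absorb}

This section proves Proposition \ref{prop-absorb}. Fix the class $\cl$. A cone field $D$ \emph{absorbs over} a compact set $V$ if, for every cone field $C$ in $\cl$ and all configurations $p,q$ of the same size, there is $h\in\Diff_0(M)$ with
\[
h(p)=q\quad\text{and}\quad h_*C\prec_VD.
\]
Call $V$ \emph{good} if some cone field absorbs over it. The empty set is good, and compact subsets of good sets are good. If $D$ absorbs over $V$ and $c\in\Diff_0(M)$, then $c_*D$ absorbs over $c(V)$. We must show that $M$ is good.

Good sets are enlarged by maps which, in the limit, forget the cone field outside $V$.

\begin{defi}
Let $V,V',K$ be compact sets and let $\beta$ be a $1$-form defined near $K$. A \emph{compression} is a $C^1$-continuous family $g_T\in\Diff_0(M)$, $T\ge1$, with the following properties.
\begin{itemize}
\item[(a)] If $\beta$ is positive on a cone field $C$ over $K$, then $(g_T)_*C$ converges uniformly over $V'$, as $T\to\infty$, to a cone field which depends only on $C|_V$.
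\item[(b)] For a dense set of configurations $q$ of each size, $g_T\inv(q)$ converges to a configuration along some sequence $T\to\infty$.
\end{itemize}
\end{defi}

\begin{lemma}\label{lem-step}
Suppose there is a compression for $V,V',K,\beta$. Suppose that $D$ absorbs over $V$, that $\beta$ is positive on $D$ over $K$, and that $\beta$ is non-integrable on the closure of $K\setminus V$. Then every compact subset of $\interior V'$ is good.
\end{lemma}

\begin{proof}
Let $D_\infty$ be the limit of $(g_T)_*D$ over $V'$, and let $X$ be a $D$-positive vector field. Over $V'$, take a cone field $D'$ which contains $D_\infty$ in its interior. Choose $T_0$ such that $(g_T)_*X$ is $D'$-positive over $V'$ for all $T\ge T_0$. Extend $D'$ to $M$, narrowing it around $(g_{T_0})_*X$ away from $V'$, so that this field is $D'$-positive everywhere.

By a partition of unity and Lemma \ref{lem-hprinciple}, there is a nowhere integrable form $\hat\beta$ which is positive on $D$ and equals $\beta$ on $K\setminus V$.

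Let $C,p,q$ be given. Assume first that $q$ is as in (b), with $g_{T_i}\inv(q)\to q'$. Choose $h$ with $h(p)=q'$ and $h_*C\prec_VD$. Then $h_*C\prec_V\hat\beta$. Lemma \ref{lem-positive} gives $c$, equal to the identity near $V$ and fixing $q'$, such that $\hat\beta$ is positive on $(ch)_*C$.

Let $C^+$ be the convex hull of $D$ and a small closed neighborhood of $(ch)_*C$. It is a cone field, since $\hat\beta$ is positive on it. It equals $D$ over $V$ and it is $\beta$-positive over $K$. By (a), $(g_T)_*C^+$ converges to $D_\infty$ over $V'$.

Choose $k_i\in\Diff_0(M)$ converging to the identity in the $C^1$ topology with $k_i(q')=g_{T_i}\inv(q)$. For large $i$, the map $h'=g_{T_i}k_ich$ sends $p$ to $q$, and $h'_*C\subset(g_{T_i})_*C^+$ is $D'$-positive over $V'$. Join a section of $h'_*C$ linearly to $(g_{T_i})_*X$, and then decrease $T$ to $T_0$. This shows that $h'_*C\prec_{V'}D'$.

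Any configuration is the image of one as in (b) by a diffeomorphism which is arbitrarily $C^1$-close to the identity. Composing with it, we see that a slight enlargement of $D'$ absorbs over any compact subset of $\interior V'$.
\end{proof}

Consider a chart with coordinates $(u,v)\in\R^j\times\R^{n-j}$ and the boxes
\[
Q=\{|u|\le3,\ |v|\le1\},\qquad Q^+=\{|u|\le3,\ |v|\le2\}.
\]

\begin{lemma}\label{lem-handle}
Let $1\le j\le n$. Suppose a compact set $V$ contains $Q\cap\{|u|\ge2\}$ and has a good neighborhood. Put $V'=Q\cup(V\setminus\interior Q^+)$. Then every compact subset of $\interior V'$ is good.
\end{lemma}

The proof uses two different compressions, both supported in $\interior Q^+$ and built from the same cutoff. Let $\lambda_\infty:[0,\infty)\to[0,\infty]$ be infinite on $[0,2]$, smooth and finite on $(2,\infty)$, equal to $(s-2)^{-2}$ for $s$ slightly larger than $2$, and zero for $s\ge5/2$. Take a smooth non-decreasing function $\phi$ with $\phi(s)=s$ for $s\le1/2$ and $\phi(s)=1$ for $s\ge2$. Then $\lambda_T=T\phi(\lambda_\infty/T)$ is smooth, equals $T$ on $[0,2]$, and equals $\lambda_\infty$ where $\lambda_\infty\le T/2$. Moreover,
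\[
\lambda_T\ge\min\{\lambda_\infty,T/2\},\qquad|\lambda_T'|=O\big((1+\lambda_T)^{3/2}\big),
\]
uniformly in $T$.

In each case, the strength of $g_T$ at a point is a value of $\lambda_T$. Property (a) will follow from two facts about points $x\in Q$.
\begin{itemize}
\item[(a1)] Where the strength is large, $(g_T)_*C(x)$ is close to a ray which does not depend on $C$ or $T$. This is uniform in $x$ and $T$.
\item[(a2)] Where $\lambda_\infty$ is finite, $g_T\inv(x)$ lies in $V$, and the germ of $g_T\inv$ at $x$ is independent of $T>2\lambda_\infty$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem-handle} for $j\le n-2$]
Write $v=(v_1,v')$, and set
\[
K=\{|u|\le2,\ v=0\},\qquad\beta=dv_1+v_2\,du_1.
\]
This form is non-integrable, and it equals $dv_1$ on $K$. Let $\Phi_s$ be a flow on $\R^{n-j}$, supported in $|v|<2$, whose generator is $(-2v_1,-v')$ on $|v|\le1$. With $\mu=1+\lambda_T(|u|)$, define
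\[
g_T\inv(u,v)=(u,\Phi_{\log\mu}(v)).
\]
On $g_T\inv(Q)$ we have $g_T(u,v)=(u,\mu^2v_1,\mu v')$, and so
\[
Dg_T=\mu^2\,dv_1\otimes\partial_{v_1}+O(\mu).
\]
For $x\in Q$, the point $g_T\inv(x)$ is within $O(\mu^{-1/2})$ of $K$. This gives (a1), with the ray of $\partial_{v_1}$. Property (a2) holds because $g_T\inv$ preserves $u$ and maps $Q$ into itself. Property (b) holds for configurations whose points in $Q^+$ have distinct $u$-coordinates.

Let $D$ absorb over a neighborhood of $V$. As $K$ is contractible, $\beta$ extends from a neighborhood of $K$ to a nonsingular form on $M$ with $D\prec_\varnothing\beta$. Lemma \ref{lem-partial} gives a $C^0$-small $c$ such that $\beta$ is positive on $c_*D$ over $K$. The cone field $c_*D$ still absorbs over $V$, and Lemma \ref{lem-step} applies.
\end{proof}

For the last two indices there is no room to compress toward the core of the handle. We use instead the fact that, in the Heisenberg group, a horizontal loop of size $\lambda$ gains a height of order $\lambda^2$. Write this group as $\mathbb C\times\R$ with
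\[
(\xi,z)(\xi',z')=(\xi+\xi',\ z+z'-\im(\bar\xi\xi')).
\]
Let $\cN$ be its quotient on the left by the lattice generated by $(1,0)$ and $(i,0)$. The forms $d\xi$ and $\alpha=dz+\im(\bar\xi\,d\xi)$ descend to $\cN$, and so does $x=\operatorname{Re}\xi$ modulo $1$. The manifold $\cN$ embeds in $\R^4$ (Appendix \ref{app}). Hence, if $B=\{w\in\R^{n-4}:|w|\le3\}$, then $\cN\times B$ embeds in $\R^{n-1}$.

\begin{proof}[Proof of Lemma \ref{lem-handle} for $j\ge n-1$]
If $j=n-1$, embed $\cN\times B$ in $\{|u|<3\}$ and put $\theta=v$. If $j=n$, embed $\cN\times B\times\R/2\pi\Z$ in $\{|u|<3\}$ as a solid of revolution with angle $\theta$. In both cases we obtain a region with coordinates $(p,w,\theta)$, where $p\in\cN$. After an isotopy in the variable $u$ which enlarges a small ball, assume that
\begin{equation}\label{eq-engulf}
\{|u|\le2\}\subset\{|w|<2,\ \cos2\pi x\ne0\}.
\end{equation}
Let $\chi(w)\ge0$ be smooth and positive exactly where $|w|<2$. Define
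\[
a=4+w_1,\quad F=\chi(w)\sin2\pi x,\quad\beta=a^2d\theta+dF,\quad K=Q\cap\{|w|\le2\}.
\]
Then $\beta(\partial_\theta)>0$ and $\beta\wedge d\beta=2a\,dF\wedge dw_1\wedge d\theta$. Thus $\beta$ is non-integrable on the right-hand side of \eqref{eq-engulf}, which contains the closure of $K\setminus V$.

With $\lambda=\lambda_T(|w|)$ and $\zeta=\lambda ae^{i\theta}$, put
\[
g_T(p,w,\theta)=\big(p\cdot(\zeta,\lambda^2F(p,w)),\ w,\ \theta\big).
\]
If $j=n-1$, first multiply $\lambda$ by a cutoff in $\theta$ which equals one on $[-1,1]$ and is supported in $(-2,2)$. On each copy of $\cN$, the map is a rotation of each central circle followed by a right translation. It is therefore a diffeomorphism, and scaling $\lambda$ to zero gives an isotopy to the identity. Extend it by the identity to $M$.

On $Q$, the function $\lambda$ is constant on the support of $F$. A direct computation then gives
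\[
g_T^*\alpha=\lambda^2\beta+\alpha+2\im(\bar\zeta\,d\xi),\qquad g_T^*d\xi=d\xi+d\zeta,
\]
and hence
\[
Dg_T=\lambda^2\,\beta\otimes\partial_z+O\big((1+\lambda)^{3/2}\big).
\]
Points of $Q$ where $\lambda$ is large are close to $K$. This gives (a1), with the ray of $\partial_z$. Since $g_T$ preserves $w$ and $\theta$, property (a2) follows from \eqref{eq-engulf}. Property (b) holds for configurations whose points in the region have distinct $\theta$-coordinates.

Let $D$ absorb over a neighborhood of $V$. In the chart, nonsingular forms are maps to $\R^n\setminus\{0\}$. A form positive on $D$ is null-homotopic near $K$, as it extends over $Q^+$. The form $\beta$ is homotopic to $d\theta$, which is null-homotopic for both embeddings. So $\beta$ extends from a neighborhood of $K$ to a nonsingular form on $M$ with $D\prec_\varnothing\beta$.

Now apply Lemma \ref{lem-partial} three times. Use case (2) for $K\cap\{|w|=2\}$, with $\rho=|w|-2$ and the form $\alpha$ above. Use it again for $K\cap\{\cos2\pi x=0\}$, with $\rho=\cos2\pi x$. Then use case (1) for $K$. The result is a $C^0$-small $c$ such that $\beta$ is positive on $c_*D$ over $K$. Lemma \ref{lem-step} applies as before.
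\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-absorb}]
First, small balls are good. To see this, use the first compression with $j=1$, $V=\varnothing$ and $V'=\{|u|\le2,\ |v|\le1\}$. Its strength on $V'$ is $T$, so (a) follows from (a1) alone.

Take a Morse function $H$ on $M$ with one local minimum and distinct critical values. The sublevel sets just above the minimum are good. Sublevel sets between two consecutive critical values are ambient isotopic, so it remains to cross a critical point of index $j\ge1$.

After adding a constant to $H$ and rescaling, assume that $H=-|u|^2+|v|^2$ on a chart containing $\{|u|,|v|\le4\}$, and that $0$ is the only critical value in $[-10,1]$. Apply Lemma \ref{lem-handle} to $V=\{H\le-1\}$. The interior of $V'$ contains
\[
\{H\le-10\}\cup\{v=0,\ |u|^2\le10\}.
\]
A downward gradient flow which is standard in the chart carries $\{H\le1\}$ into any neighborhood of this set. Hence $\{H\le1\}$ is good. By induction, $M$ is good.
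\end{proof}

\section{Collapses and columns}\label{sec-columns}

\begin{assumption}
From now on, $f_0$ preserves the class $\cl$, and $D$ is given by Proposition \ref{prop-absorb}. We fix a smooth $D$-positive vector field $X$ and a smooth form $\vartheta$, positive on $D$, with $\vartheta(X)=1$. The metric is such that $X$ is a unit field orthogonal to $\ker\vartheta$, and $D\subset C(1)$.
\end{assumption}

A \emph{collapse} is a smooth map $M\to M$ which is a $C^\infty$ limit of elements of $\Diff_0(M)$. The goal of this section is a collapse whose Jacobian is concentrated in thin columns, and which widens cones by a bounded amount.

Let $\varphi^U_t$ be the flow of a vector field $U$. For a function $\tau$, define $\varphi^U_\tau(x)=\varphi^U_{\tau(x)}(x)$. Its derivative at $x$ is
\begin{equation}\label{eq-time}
v\mapsto D\varphi^U_t\,v+d\tau(v)\,U,\qquad t=\tau(x),
\end{equation}
so its Jacobian is a positive multiple of $1+U\tau$. If $1+U\tau>0$, then $\varphi^U_\tau$ is joined to the identity by the local diffeomorphisms $\varphi^U_{s\tau}$, and it lies in $\Diff_0(M)$. If $1+U\tau\ge0$, letting $s\to1$ shows that it is a collapse.

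\begin{lemma}\label{lem-concentrate}
Let $U$ be a vector field of unit length near a compact set $A$, and let $P>1$. There is $L$ such that, for all small $r$, there are a $Pr$-separated finite set $\Gamma\subset M$ and a smooth function $\tau$ with
\[
|\tau|\le Lr,\qquad|d\tau|\le L,\qquad1+U\tau\ge0,
\]
and $1+U\tau=0$ on $A\setminus\bigcup_{q\in\Gamma}B(q,r)$.
\end{lemma}

\begin{proof}
Write $J(x,s)=\varphi^U_{[-sr,sr]}(x)$, and let $s\ge P$ be a large constant. We choose the points of $\Gamma$ one at a time. As long as there is $x\in A$ such that $J(x,10s)$ misses all of the balls $B(q,r/2)$ chosen so far, add a point of $J(x,s)$ at distance at least $Pr$ from the earlier points.

To see that this is possible, consider two earlier points $q,q'$ within $Pr$ of $J(x,s)$, where $q'$ was chosen after $q$. Then $J(q',9s)$ misses $B(q,r/2)$. For small $r$, all of this takes place in a nearly isometric flow box. The projections of $q$ and $q'$ to a transversal are thus at least $r/4$ apart, and they lie within $2Pr$ of the projection of $x$. The number of such points is bounded in terms of $n$ and $P$. Each excludes an arc of $J(x,s)$ of length at most $3Pr$, so there is room if $s$ is large.

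The process stops by compactness. Take functions $\chi_i\ge0$ supported in balls $B(x_i,r/4)$ with $x_i\in A$, such that $\sum\chi_i\le1$ with equality on $A$, and $\sum|d\chi_i|=O(1/r)$. There are times $|t_i|\le10sr$ such that $\varphi^U_{t_i}$ maps the support of $\chi_i$ into some $B(q,r)$. Put
\[
\tau=-\sum_i\int_0^{t_i}\chi_i\circ\varphi^U_{-t}\,dt.
\]
Then $1+U\tau=1-\sum\chi_i+\sum\chi_i\circ\varphi^U_{-t_i}$, and the bounds follow.
\end{proof}

Write $I=[-1,1]$. A \emph{block} of radius $r$ at a point $q$ is the chart
\[
(x,t)\mapsto\varphi^X_{rt}(\exp_q(rx)),\qquad(x,t)\in[-100,100]^{n-1}\times[-100,100],
\]
where $\R^{n-1}$ is identified isometrically with $\ker\vartheta(q)$. In this and similar charts, a vector $(v_x,v_t)$ has \emph{slope at most $a$} if $v_t>0$ and $|v_x|\le av_t$. As $r\to0$, this condition converges to membership of $C(a)$.

\begin{lemma}\label{lem-blocks}
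For every $a>0$, there are finitely many disjoint blocks of arbitrarily small radii and a collapse $\pi$ such that
\begin{enumerate}
\item $\vartheta(D\pi\,v)>0$ for every non-zero $v\in C(a)$, and
\item the Jacobian of $\pi$ is supported in the open cubes $(-1,1)^n$ of the blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $2(n-1)>n$, the bundle $\ker\vartheta$ has sections $U_1,U_2$ without common zeros. Rescale them so that $U_i$ has unit length near a compact set $A_i$, where the interiors of $A_1$ and $A_2$ cover $M$. Apply Lemma \ref{lem-concentrate} with $P=10^4n$ and radii $r_2\ll r_1\ll1$. This gives sets $\Gamma_i$ and collapses $\pi_i$. Put $\pi=\pi_1\circ\pi_2$.

The norms $\|D\pi_i\|$ are bounded independently of the radii. As $\vartheta(U_i)=0$, formula \eqref{eq-time} gives $\vartheta(D\pi_iv)=\vartheta(v)+O(r_i)|v|$. This proves (1).

Keep those $q\in\Gamma_1$ with $B(q,Pr_1/2)\subset A_1$. Suppose the Jacobian of $\pi$ is not zero at $x$, and let $y=\pi_2(x)$. If $y\in B(q,r_1)$ for a kept point $q$, then $x\in B(q,2r_1)$. Otherwise, $y$ is within $Pr_1$ of $M\setminus A_1$, and it lies outside $B(q,Pr_1/2)$ for every kept $q$. In this case $x\in A_2$, and so $x\in B(q',r_2)$ for a point $q'\in\Gamma_2$ at distance at least $Pr_1/3$ from the kept points of $\Gamma_1$. Keep all such $q'$. The blocks of radius $3r_i$ at the kept points of $\Gamma_i$ are disjoint and satisfy (2).
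\end{proof}

Next we cut each block into columns. Fix a smooth even function $\psi\ge0$ on $\R$, positive exactly on $(-\frac12,\frac12)$, with $\int\psi=3$. For $y\in\R^{n-1}$, put $\Psi(y)=\prod_l\psi(y_l)$. Given a small $\eps>0$, the \emph{columns} are the embeddings
\[
b_i:I^{n-1}\times I\to M,\qquad b_i(y,t)=(x_i+\eps y,t),
\]
where $x_i$ runs over $3\eps\Z^{n-1}\cap I^{n-1}$ in each of the blocks.

Choose a smooth non-decreasing function $S_\eps:\R\to\R$ with $S_\eps(0)=0$ and
\[
S_\eps'(x)=\sum_{k\in\Z}\psi(x/\eps-3k)\quad\text{for }|x|\le3/2.
\]
We require it to equal the identity outside $[-2,2]$ and to satisfy $S_\eps-\mathrm{id}=O(\eps)$ and $S'_\eps=O(1)$. For each of the first $n-1$ coordinates $x_l$ of a block, consider the map which replaces $x_l$ by $x_l+\chi\cdot(S_\eps(x_l)-x_l)$. Here $\chi$ is a fixed cutoff in the other coordinates, equal to one on $[-2,2]^{n-1}$. Each of these maps is a collapse. Let $\pi_\eps$ be their composition, taken over all blocks. It preserves $t$, and on $[-2,2]^n$ it applies $S_\eps$ to each of the other coordinates.

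In block coordinates, $D\pi_\eps$ is bounded independently of $\eps$. There is thus a constant $a_0\ge1$, depending only on $n$, such that $D\pi_\eps$ maps vectors of slope at most $20$ into $C(a_0)$ when the blocks are small. We now fix $\pi$ and the blocks by applying Lemma \ref{lem-blocks} with $a=a_0$. We take the radii so small that, in addition, non-zero vectors of $C(1)$ have slope at most $2$.

Call a non-zero vector \emph{upright} if it has slope at most $20$ in a block, or if it lies in $C(1)$ outside the blocks. By construction, there is $a_1$, independent of $\eps$, such that
\begin{equation}\label{eq-upright}
D(\pi\circ\pi_\eps)\,v\in C(a_1)\setminus\{0\}\quad\text{for every upright }v.
\end{equation}

The next lemma is the only place where Proposition \ref{prop-absorb} is used. A \emph{flow box} for a vector field $Y$ is an embedding of $I^{n-1}\times I$ which sends $\partial_t$ to a positive multiple of $Y$.

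\begin{lemma}\label{lem-place}
Let $\eps$ be small, let $Y$ be a smooth vector field in the class $\cl$, and let $e_i$ be disjoint flow boxes for $Y$, one for each column. Then there is $G\in\Diff_0(M)$ such that $G_*Y$ is upright and $G\circ e_i=b_i$ for all $i$, up to a reflection in the coordinate $y_1$.
\end{lemma}

\begin{proof}
\emph{Step 1: shrinking the boxes.} Extend the $e_i$ to disjoint embeddings of $\R^{n-1}\times\R$ which still send $\partial_t$ to positive multiples of $Y$. For $0<\lambda\le1$, let $k_\lambda$ be a radial diffeomorphism of $\R^{n-1}$, supported in a fixed ball, which equals $\lambda y$ on $I^{n-1}$. In each extended box, define
\[
F_\lambda(y,t)=\big(y+\chi(t)(k_\lambda(y)-y),\ t\big),
\]
where $\chi$ is a cutoff equal to one on $I$. The fields $(F_\lambda)_*Y$ have bounded slope, so they lie together with $Y$ in a single cone field. Proposition \ref{prop-absorb} gives $h$ which maps this cone field into $D$ and sends $e_i(0)$ to $b_i(0)$.

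Put $G_1=h\circ F_\lambda$. Then $Y_1=(G_1)_*Y$ lies in $D$, and $G_1e_i(y,t)=he_i(\lambda y,t)$ on $I^n$. The curve $he_i(0,\cdot)$ crosses the plane $t=0$ of its block transversally at $b_i(0)$. For small $\lambda$, there are therefore smooth functions $t_i$ close to zero such that
\[
G_1e_i(y,t_i(y))=(u_i(y),0),
\]
where $u_i$ embeds $I^{n-1}$ in $x_i+\eps I^{n-1}$. Reflect $b_i$ if necessary, so that $u_i$ and $b_i(\cdot,0)$ have the same orientation.

\emph{Step 2: making the field vertical.} In a block, $Y_1$ is proportional to $(v(x,t),1)$ with $|v|\le2$. Let $\Phi_t$ be the flow of the time-dependent field $v$, cut off outside $[-4,4]^{n-1}$. For small $r$, take a function $\mu$ supported in $[-3r,3r]$ with $|\mu'|\le1$ and $\mu(t)=t$ on $[-r,r]$. The diffeomorphism $(x,t)\mapsto(\Phi_{\mu(t)}\inv(x),t)$ takes $Y_1$ to a field of slope at most $5$ which is vertical on $[-3,3]^{n-1}\times[-r,r]$.

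We stretch this thin slab onto $[-3,3]^n$ by the inverse of
\[
(x,t)\mapsto(x,\ t-\chi_1(x)\tau(t)).
\]
Here $\tau$ is supported in $[-10,10]$, equals $(1-r/3)t$ on $[-3,3]$, and satisfies $|\tau|\le4$ and $-1\le\tau'<1$. The cutoff $\chi_1$ equals one on $[-3,3]^{n-1}$ and satisfies $|d\chi_1|\le1/40$. A vector $(v,1)$ with $|v|\le5$ is sent to a vector with the same horizontal part and with vertical part
\[
\frac{1+\tau\,d\chi_1(v)}{1-\chi_1\tau'}\ge\frac14.
\]
The new field thus has slope at most $20$, and it is vertical on $[-3,3]^n$. Both maps in this step fix the plane $t=0$ pointwise.

\emph{Step 3: inflating the tubes.} Join $u_i$ to $b_i(\cdot,0)$ through embeddings in $x_i+\eps I^{n-1}$ as follows. Shrink $u_i$ by a strong homothety centered at $x_i$, follow the shrunken copy of any isotopy between the two embeddings, and expand again. This path can be run in unit time with speed $O(\eps)$. Extending its velocity field gives an ambient isotopy $k_s$, $0\le s\le1$, supported near these cubes and with speed at most one.

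Apply the map $(x,t)\mapsto(k_{\chi_2(t)}(x),t)$, where $\chi_2$ is supported in $(-3,3)$, equals one on $I$, and satisfies $|\chi_2'|\le1$. The field remains upright. Let $G_2$ be the composition of all the maps so far. If $r$ is small, then
\[
G_2\inv b_i(y,t)=e_i(y,\hat t_i(y,t))\quad\text{with }\partial_t\hat t_i>0.
\]
Finally, extend the maps $e_i(y,t)\mapsto e_i(y,\hat t_i(y,t))$ to a diffeomorphism supported in the extended boxes which preserves each vertical line. It only rescales $Y$. Precomposing $G_2$ with it gives $G$.
\end{proof}

\section{An invariant volume}\label{sec-volume}

In this section and the next, $L\ge1$ is a constant which depends only on $n$. It is increased finitely many times below. With its final value, put
\[
\delta=\frac1{400L},\qquad\ell=30L,\qquad R=100L.
\]
The estimates which determine $L$ do not involve these three numbers.

Shrink the metric on $\ker\vartheta$ so that the cone field $C(a_1)$ of \eqref{eq-upright} becomes $C(\delta)$. Then multiply the whole metric by a large constant, and rescale $X$ to have unit length. This second change does not affect the cones. The blocks and the maps $\pi$ and $\pi_\eps$ are left as they were.

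\begin{lemma}\label{lem-charts}
If the constant is large enough, there are charts with coordinates $(y,t)\in[-R,R]^n$, indexed by $j=1,\dots,J$, such that
\begin{enumerate}
\item $X=\partial_t$, and the metric is as $C^2$-close to the Euclidean one as we wish,
\item the cubes $[-\frac14,\frac14]^n$ cover $M$, and no point lies in more than $L$ of the cubes $I^n$, and
\item the disks $I^{n-1}\times\{0\}$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
After the rescaling, every point is the center of an arbitrarily large chart as in (1). Use the points of a maximal $\frac18$-separated set. Item (2) holds even if each chart is translated in $t$ by at most $\frac1{16}$. Choose these translations one at a time. The number of earlier disks near the current center is bounded in terms of $n$, and each of them lies in an arbitrarily thin horizontal slab of the current chart. So some translation avoids them all.
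\end{proof}

We identify densities with functions in each chart. Define the volume
\[
m=\sum_j\omega_j,\qquad\omega_j=\Psi(y)\psi(t)\,|dy\,dt|\ \text{ in the $j$-th chart}.
\]
Its total mass is $3^nJ$. In every chart, $L\inv\le m\le L$ and $|dm|\le L$. Choose $0<d_0<1$ such that the \emph{stacks} $W_j=I^{n-1}\times[-d_0,d_0]$ are disjoint.

Two parameters remain free. The first is $\eps$. The second, $\eta$, is introduced below and is always taken small in terms of $\eps$. Constants in $O(\cdot)$ are independent of both.

Assign the column $b_i$ to the stack $W_j$ for which $j$ is congruent modulo $J$ to the first coordinate of $x_i/(3\eps)$. There are $O(\eps^{1-n})$ columns. So for some $c_0>0$ independent of $\eps$, we can choose disjoint \emph{layers}
\[
e_i(y,t)=(y,\ t_i+c_0\eps^{n-1}t),\qquad(y,t)\in I^{n-1}\times I,
\]
each inside its assigned stack. Apply Lemma \ref{lem-place} to the field $(f_0)_*X$ and the flow boxes $f_0\circ e_i$, and define
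\[
\sigma=\pi\circ\pi_\eps\circ G\circ f_0.
\]
This map is the $C^\infty$ limit, as $\eta\to0$, of diffeomorphisms $\sigma_\eta$ isotopic to $f_0$. By \eqref{eq-upright},
\begin{equation}\label{eq-sigmaX}
D\sigma\,X\in C(\delta)\setminus\{0\}\quad\text{on all of }M.
\end{equation}
Up to the reflection, $\sigma\circ e_i=\pi\circ\pi_\eps\circ b_i$. Therefore
\begin{equation}\label{eq-layers}
\|\partial_y\sigma\|=O(\eps)\quad\text{and}\quad|D\sigma\,X|\inv=O(\eps)\quad\text{on the layers}.
\end{equation}
Outside the layers we have no bound on $D\sigma$ which is uniform in $\eps$, and we will not need one.

Let $\nu=\sigma^*m$. This is a smooth non-negative density. Denote its support by $Z$.

\begin{lemma}\label{lem-marginal}
The set $Z$ lies in the union of the sets $e_i(\frac12I^{n-1}\times I)$, and $\nu=O(1)$. In the stack $W_j$,
\[
P_j(y,t):=\int_{-d_0}^t\nu(y,s)\,ds=p_j(t)\Psi(y)+O(\eps),
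\]
where each $y$-derivative of the error is also $O(\eps)$, the function $p_j\ge0$ is non-decreasing, and $p_j(d_0)\to3$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Write $\pi^*m=\mu(x,t)\,|dx\,dt|$ in the blocks. The function $\mu$ is smooth, independent of $\eps$, and supported in the cubes $(-1,1)^n$. For small $\eps$, the density $(\pi\pi_\eps)^*m$ is supported in the columns, and
\[
b_i^*(\pi\pi_\eps)^*m=\eps^{n-1}\Psi(y)\,\mu(x_i+\eps S(y),t)\,|dy\,dt|,
\]
where $S(y)$ has coordinates $\int_0^{y_l}\psi$. Up to a reflection, which preserves $\Psi$, this is $e_i^*\nu$. The first two claims follow.

Replacing $\mu(x_i+\eps S(y),t)$ by $\mu(x_i,t)$ changes this density and its derivatives by $O(\eps^n)$. Summing over the layers gives the formula for $P_j$. The number $p_j(d_0)$ is the sum of $\eps^{n-1}\int\mu(x_i,t)\,dt$ over the columns assigned to $W_j$. This Riemann sum converges to $3^{1-n}J\inv\int_M\pi^*m=3$.
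\end{proof}

So each stack carries almost the same mass as $\omega_j$ on each orbit segment of $X$. We spread this mass out by a time change. Say that a chart is \emph{adapted} at a point $z$ if $z$ lies in its stack, or if $z$ lies in its cube $I^n$ and in no stack. Every point has an adapted chart.

\begin{lemma}\label{lem-time}
For small $\eps$ and $\eta$, there are a volume $m_\eta$ and a function $\tau$ such that $\gamma=\varphi^X_\tau$ is a diffeomorphism and
\begin{enumerate}
\item $\gamma^*m_\eta=\sigma_\eta^*m$,
\item $m_\eta\to m$ in the $C^\infty$ topology as $\eta\to0$ and then $\eps\to0$,
\item $|\tau|\le L$, and at each point, in an adapted chart,
\[
|\partial_y\tau|\le L,\qquad0<1+\partial_t\tau\le L\,\sigma_\eta^*m,
\]
\item for fixed $\eps$, the function $\tau$ converges in the $C^\infty$ topology as $\eta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu_j$ be the part of $\nu$ in $W_j$. In the $j$-th chart, define densities
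\[
\omega_j'=\tfrac13P_j(y,d_0)\psi(t),\qquad H_j=\int_{-1}^t(\nu_j-\omega'_j)(y,s)\,ds.
\]
Both are supported in $I^n$. By Lemma \ref{lem-marginal}, $\omega_j'\to\omega_j$ in the $C^\infty$ topology as $\eps\to0$. The same lemma bounds $H_j$ and $\partial_yH_j$ by $L$. Outside $W_j$, the derivative $\partial_tH_j=-\omega_j'$ is also bounded by $L$. The stacks are disjoint. So after increasing $L$, the density $H=\sum H_j$ satisfies $|H|\le L$, and $|\partial_yH|\le L$ at each point in an adapted chart.

Put $m_\eta=\sum\omega_j'+\sigma_\eta^*m-\nu$. Then (2) holds, so $m_\eta$ is a volume, and in each chart
\[
\partial_tH=\sigma_\eta^*m-m_\eta.
\]
Define $\tau$ pointwise by $\int_0^\tau(\varphi^X_s)^*m_\eta\,ds=H$. In a chart, this reads
\[
\int_0^{\tau(y,t)}m_\eta(y,t+s)\,ds=H(y,t).
\]
The implicit function theorem gives (4), and the bounds on $m$ and $H$ give the bounds on $\tau$ and $\partial_y\tau$. Differentiating in $t$ gives
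\[
m_\eta(y,t+\tau)\,(1+\partial_t\tau)=(\sigma_\eta^*m)(y,t).
\]
This proves (1) and the rest of (3), and it shows that $\gamma\in\Diff_0(M)$.
\end{proof}

By (1), the volumes $m_\eta$ and $m$ have the same total mass. By (2) and Moser's construction \cite{Mo}, there is $h\in\Diff_0(M)$, as $C^1$-close to the identity as we wish, with $h^*m_\eta=m$. Define
\[
f=\sigma_\eta\circ\gamma\inv\circ h.
\]
Then $f$ is a smooth diffeomorphism isotopic to $f_0$, and $f^*m=m$.

\section{Cone estimates}\label{sec-estimates}

We show that $f$ is of baker type for the cone field $C(2\delta)$, the length $\ell$ fixed above, and the set $\cG=h\inv\gamma(Z)$. Assume that $h$ and the charts change lengths by less than one percent, and that $Dh$ maps the non-zero vectors of $C(2\delta)$ to vectors of slope at most $4\delta$ in the charts. For a point or curve $x$, write $\hat x=\gamma\inv h(x)$, so that $f(x)=\sigma_\eta(\hat x)$. The estimates \eqref{eq-layers} hold for $\sigma_\eta$ as well.

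In each of the following lemmas, $\eps$ is small and $\eta$ is small in terms of $\eps$.

\begin{lemma}\label{lem-B1}
Property {\rm(B1)} holds, with $\Lambda\to\infty$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $v\in C(2\delta)$ be a unit vector at $x$. In a chart adapted at $\hat x$, write $Dh\,v=(v_y,v_t)$. Since $\gamma(y,t)=(y,t+\tau)$,
\begin{equation}\label{eq-Df}
D(\gamma\inv h)\,v=(v_y,0)+\lambda X,\qquad\lambda=\frac{v_t-\partial_y\tau\cdot v_y}{1+\partial_t\tau}\ge\frac1{2L\,(\sigma_\eta^*m)(\hat x)}.
\end{equation}
Thus $Df\,v=D\sigma_\eta(v_y,0)+\lambda D\sigma_\eta X$. By \eqref{eq-sigmaX}, the second term lies in $C(3\delta/2)$.

If $\hat x\in Z$, then $\lambda\inv=O(1)$ by Lemma \ref{lem-marginal}. By \eqref{eq-layers}, the first term is $O(\eps)$ and the second has length at least a constant times $\eps\inv$. This gives (B1) on $\cG$ when $\eps$ is small.

Now fix $\eps$. On the closure of $M\setminus Z$, the density $\sigma_\eta^*m$ tends to zero uniformly as $\eta\to0$, and so $\lambda\to\infty$. Meanwhile $D\sigma_\eta$ converges to $D\sigma$, and $D\sigma\,X$ is nowhere zero. The first term stays bounded and the second becomes arbitrarily long.
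\end{proof}

\begin{lemma}\label{lem-B3}
Property {\rm(B3)} holds, where $C_0$ and $\delta_0$ depend only on $n$, and $E$ is independent of $\eta$.
\end{lemma}

\begin{proof}
Let $x,z,c$ be as in (B3), and put $d=d(x,z)$. In a chart adapted at $\hat x$, let $\Delta$ be a horizontal disk centered at $\hat x$. If $x\in\cG$, take its radius to be $\frac12$, so that $\Delta$ lies in a layer. Otherwise, take a radius $r_0\le\frac12$ so small that $|\partial_y\tau|\le2L$ on $\Delta$. By Lemma \ref{lem-time}(4), $r_0$ may be chosen independently of $x$ and $\eta$.

In both cases, $\gamma(\Delta)$ is the graph of a $2L$-Lipschitz function $u$, and it passes through $h(x)$. The curve $h(c)$ has slope at most $4\delta$. Along it, $t-u(y)$ increases at least half as fast as $t$, and at $h(z)$ this quantity is at most $10Ld$ in absolute value. So there is $C_0$, depending only on $n$, with the following property. If $C_0d$ is less than the radius of $\Delta$, then $c$ has a point $z'$ within $C_0d$ of $z$ along $c$, such that $\hat z'\in\Delta$ and $|\hat z'-\hat x|\le C_0d$. In this case
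\[
d(f(x),f(z'))\le C_0\,d\,\sup_\Delta\|\partial_y\sigma_\eta\|.
\]

Put $\delta_0=1/(4C_0)$. For $x\in\cG$, the estimate always applies, and its right-hand side is $O(\eps)d\le d/4$. For $x\notin\cG$ and $C_0d<r_0$, it gives a factor bounded independently of $\eta$. In the remaining case, take $z'=z$ and the factor $C_0\operatorname{diam}(M)/r_0$.
\end{proof}

\begin{lemma}\label{lem-B2}
Property {\rm(B2)} holds, with $N$ independent of $\eta$.
\end{lemma}

\begin{proof}
Let $c$ be a cone curve of length $\ell$ with unit speed. Both $h(c)$ and $\hat c$ lie in a single chart. By \eqref{eq-Df}, the velocity of $\hat c$ is a positive multiple of $X$ plus a vector of length at most one. The coordinate $t$ stays in $[-R,R]$ along $\hat c$, so the length of $\hat c$ is bounded in terms of $n$. As $D\sigma_\eta$ converges, the length of $f(c)$ is at most $N\ell$ for some $N$ independent of $\eta$.

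By Lemma \ref{lem-B1}, we may assume $\Lambda>3N$. Then the middle third of $c$ meets $\cG$. The corresponding point of $\hat c$ lies in a stack $W_j$ and has $y\in\frac12I^{n-1}$. In the $j$-th chart, the curves $h(c)$ and $\hat c$ have the same $y$-coordinate, which varies by at most $5\delta\ell<\frac12$. Their $t$-coordinates differ by at most $L$, and $h(c)$ continues for a height of at least $9L$ on each side of this point. Therefore $\hat c$ crosses $W_j$ from bottom to top, and it meets every horizontal slice of every layer in $W_j$.

It follows that $f(c)$ passes within $O(\eps)$ of $\pi(x_i,t)$, for every $t\in I$ and every column assigned to $W_j$. The points $(x_i,t)$ are $O(\eps)$-dense in the cubes $I^n$ of the blocks. The map $\pi$ sends the union of these cubes onto $M$, because $\pi$ is surjective, its regular values are dense, and its regular points lie in the cubes. Hence $f(c)$ is $O(\eps)$-dense. For small $\eps$, it is $\delta_0/2$-dense.
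\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-build}]
Fix $\eps$ small enough for Lemmas \ref{lem-B1}--\ref{lem-B2}. As $\eta\to0$, the constants $N$ and $E$ stay fixed while $\Lambda\to\infty$. So (B4) holds for small $\eta$, and $f$ is of baker type.
\end{proof}

Together with Section \ref{sec-reduction} and the appendix, this completes the proof of the Main Theorem.

\appendix

\section{Two facts from differential topology}\label{app}

\subsection{Proof of Lemma \ref{lem-hprinciple}}

Among $1$-jets of nonsingular forms, the condition $\beta\wedge d\beta=0$ says that $d\beta$ vanishes on $\ker\beta$. It defines a submanifold of codimension $(n-1)(n-2)/2$, which exceeds $n$ when $n\ge5$. Item (1) follows from Thom's transversality theorem.

For item (2), we use Gromov's theorem that an open and ample first-order differential relation satisfies the parametric, relative and $C^0$-dense $h$-principle; see \cite[Section 2.4]{Gr} or \cite[Chapter 18]{EM}. A principal subspace consists of the jets at a point with a given value and a given derivative along a hyperplane $\ker\xi$. A relation is ample if every component of its intersection with a principal subspace has the whole subspace as its convex hull.

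The relation $\beta\wedge d\beta\ne0$ is open. Within a principal subspace, $d\beta$ varies by $\xi\wedge\zeta$, where $\zeta$ is an arbitrary covector. If $\beta\wedge\xi=0$, the relation holds on all of the subspace or on none of it. Otherwise, the map $\zeta\mapsto(\xi\wedge\zeta)|_{\ker\beta}$ has rank $n-2$. The relation then fails at most on an affine subspace of codimension $n-2\ge2$. So it is ample.

A formal solution is, up to a contractible choice, a pair $(\beta,\omega)$ of a $1$-form and a $2$-form with $\beta\wedge\omega\ne0$. Write the given path as $\beta_t=A_t^*\beta_0$, where the $A_t$ are automorphisms of $TM$ equal to the identity for $t=0$ and near $A$. Then $(\beta_t,A_t^*d\beta_0)$ is a path of formal solutions which is holonomic for $t=0$ and near $A$. Gromov's theorem gives the required path.\qed

\subsection{The nilmanifold $\cN$ embeds in $\R^4$}

This is known \cite{CH}, and we recall a short argument. The center of the lattice is generated by the commutator of its two generators, so $\cN$ is the circle bundle over the torus with Euler number $\pm1$. It is obtained by $(0,0,\pm1)$-surgery on the Borromean rings. Blowing down the third component presents it as $0$-surgery on both components of a Whitehead link.

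Place this link in the equator $S^3\subset S^4$. Its components are unknotted, so one bounds a smooth disk in the upper hemisphere and the other bounds a smooth disk in the lower hemisphere. Both disks induce the $0$-framing. Ambient surgery on $S^3$ along them produces a copy of $\cN$ in $S^4$. This hypersurface is two-sided and misses a point, so it lies in $\R^4$ with a product neighborhood.

\end{document}
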